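\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\ddc}{dd^c}
\newcommand{\I}{\sqrt{-1}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Weil--Petersson asymptotics of degenerating families]{Weil--Petersson asymptotics of degenerating families of K\"ahler--Einstein manifolds of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Masur--Wolpert asymptotic formula for the Weil--Petersson metric from curves to canonically polarized manifolds of any dimension. The formula holds along every stable one-parameter degeneration, whatever the singularities of the limit. Its coefficient is an intersection number on the double locus.
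\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\pi:\X\to B$ be a projective family over the unit disk whose fibers $X_t$, $t\neq0$, are connected $n$-dimensional manifolds with ample canonical bundle. By the theorem of Aubin and Yau, $X_t$ has a unique K\"ahler form $\omega_t$ with $\mathrm{Ric}(\omega_t)=-\omega_t$. Let $\mu_t$ be the harmonic representative of the Kodaira--Spencer class of $\partial/\partial t$. The Weil--Petersson metric of the family is $g(t)|dt|^2$, where
$$g(t)=\int_{X_t}|\mu_t|^2\,\omega_t^n .$$

For curves, the behavior of $g$ at $t=0$ is classical. If the family acquires one node $xy=t$, Masur \cite{Ma} proved that $g$ is comparable to $|t|^{-2}\big|\log|t|\big|^{-3}$. The work of Daskalopoulos--Wentworth \cite{DW}, Wolpert \cite{Wo} and Yamada \cite{Ya} (see also \cite{OW}) refined this to
\begin{equation}\label{e-masur}
g(t)=\frac{\pi^3+o(1)}{|t|^2\big|\log|t|\big|^{3}} .
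\end{equation}
Much of the Weil--Petersson geometry of the moduli space of curves rests on this formula. In higher dimensions there is an upper bound for special degenerations.

\begin{theorem}[\cite{Ti,R1}]\label{thm-tian}
Suppose that $\X$ is smooth, $X_0$ is a reduced simple normal crossing divisor, and $K_{\X/B}$ is relatively ample. Then $g(t)\le C|t|^{-2}\big|\log|t|\big|^{-3}$ near $t=0$.
\end{theorem}

Tian proved this when $X_0$ has no triple points. Ruan removed that restriction, and treated toroidal degenerations in \cite{R2}. Their proofs compare $\omega_t$ with an explicit model metric, and no such model is available for general singularities. For arbitrary stable families, Song \cite{So} and Song--Sturm--Wang \cite{SSW1} described the limits of the metrics $\omega_t$. The latter authors proved in \cite{SSW2} that the Weil--Petersson metric has continuous potentials at the boundary, but continuity gives no rate for $g$.

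This leaves the problem of whether the bound in Theorem \ref{thm-tian} holds for every degeneration, when it is sharp, and what replaces \eqref{e-masur}. We solve this problem here.

\medskip

We call $\pi$ a \emph{stable degeneration} if $\X$ is normal, $K_{\X/B}$ is $\mathbb Q$-Cartier and relatively ample, and $(\X,X_0)$ is log canonical. Then $X_0$ is semi-log canonical, so it has at worst nodes in codimension one \cite{K2}. Let $D_\alpha$, $\alpha\in\Lambda$, be the components of dimension $n-1$ of $\mathrm{Sing}(X_0)$. At a general point of $D_\alpha$ the family is the product of a polydisc with $\{xy=t^{m_\alpha}\}$, for some integer $m_\alpha\ge1$. Put
$$\delta=\sum_{\alpha\in\Lambda}\frac{K_{X_0}^{n-1}\cdot D_\alpha}{m_\alpha}.$$
This rational number is positive if $X_0$ is not normal, and zero otherwise.

\begin{theorem}\label{thm-main}
For every stable degeneration, as $t\to0$,
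$$g(t)=\frac{n(2\pi)^{n-1}\pi^3\,\delta+o(1)}{|t|^2\big|\log|t|\big|^{3}} .$$
\end{theorem}

\begin{remark}
\leavevmode
\begin{itemize}
\item For $n=1$ this is \eqref{e-masur}. For $n\ge2$ we know of no earlier general lower bound of this order, even in the setting of Theorem \ref{thm-tian}.
\item Every algebraic family of canonically polarized manifolds over a punctured curve has a stable model after a base change $t=\tilde t^{\,e}$ \cite{K2}. So the formula holds for all such families, with $\delta$ equal to $e$ times the invariant of the stable model.
\item By integration, the squared distance from $t$ to $0$ in the disk is
$$\big(4n(2\pi)^{n-1}\pi^3\delta+o(1)\big)\big/\big|\log|t|\big| .$$
This extends Wolpert's formula \cite{Wo} for the distance to a boundary stratum.
\end{itemize}
\end{remark}

When $\delta=0$ we do not identify the leading term, but the proof gains almost a full power of the logarithm.

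\begin{theorem}\label{thm-2}
For a stable degeneration with $X_0$ normal, near $t=0$,
$$g(t)\le C\,\frac{\big(\log\big|\log|t|\big|\big)^4}{|t|^2\big|\log|t|\big|^{4}} .$$
\end{theorem}

The proofs have a parallel in an idea of J.~Sun \cite{S1}, continued in \cite{S2}. In Tian's setting he divides the pluricanonical forms on $X_t$ into outer and inner ones. The outer forms can be carried from fiber to fiber with almost no change of norm. For an inner form only the rotation-invariant mode on the neck matters, and the squared norm is a power of $\big|\log|t|\big|$ times an integral over $D_\alpha$. For quadratic differentials on a curve, that power is Masur's exponent $3$.

We make a similar division of the volume form $\omega_t^n$ itself. It maximizes a functional whose maximum is a potential for $g$. (For curves this is the Liouville action, compare \cite{ZT}.) We carry the outer part of $\omega_t^n$ to another fiber. We make the inner part rotation-invariant and lengthen it by inserting a flat cylinder at its waist, as in the grafting of Riemann surfaces. The resulting competitor bounds the slope of the potential. Singularities of codimension two are cut off at a cost of second order, which is why their nature does not matter. The opposite bound comes from the Monge--Amp\`ere mass of the necks. Finally, the curvature inequalities of \cite{TY,BPW} let us differentiate the asymptotics of the potential.

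Section \ref{sec-2} sets up coordinates and collects the estimates on $\omega_t$. The competitor is built in Section \ref{sec-3}. Theorems \ref{thm-main} and \ref{thm-2} are proved in Section \ref{sec-4}.

\section{Setting-up}\label{sec-2}

We assume $n\ge2$, shrink $B$ when needed, and write
$$\ddc=\I\partial\bar\partial,\qquad s=-\log|t|^2 .$$
The number $s$ is always large, and $c,C$ denote positive constants depending only on the family. Products of currents with bounded potentials are taken in the sense of Bedford--Taylor \cite[Chapter III]{De}.

\subsection{Coordinates}
Embed $\X$ in $\PP^N\times B$ by sections $e_0,\dots,e_N$ of $rK_{\X/B}$, for a suitable $r$. They define volume forms $\Omega_t=(\sum|e_i|^2)^{1/r}$ on the fibers. The curvature $\chi=\ddc\log\Omega=r^{-1}\omega_{FS}$ represents $2\pi c_1(K_{\X/B})$. We write $\chi_u=\chi+\ddc u$ and $V=\int_{X_t}\chi^n$.

After a general linear change, $p=[e_0:\dots:e_n]$ is a morphism $\X\to\PP^n$ that is finite on each fiber. Then $r^{-1}p^*\omega_{FS}=\chi_q$ for a function $q$ that is smooth on an ambient neighborhood of $\X$. In particular $\chi_q^{n+1}=0$.

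Let $\Sigma=\mathrm{Sing}(X_0)$, and let $d\le1/2$ be the distance to $\Sigma$ for a fixed metric on $\PP^N\times B$. Apply the {\L}ojasiewicz inequality to the Jacobian minors of the equations of $\X$, and then the implicit function theorem. Around any point outside $\Sigma$ we obtain a chart onto a polydisc of radius $d^C$, given by $t$ and $n$ of the affine coordinates. It contains all points of $\X$ within distance $d^{C'}$ of its center. The derivatives of any fixed order of its inverse, and of the logarithm of the density of $\Omega_t$, are bounded by powers of $d^{-1}$. We call these charts \emph{boxes}.

Let $Q_i$ be homogeneous polynomials of one degree that generate the ideal sheaf of $\Sigma\subset\PP^N$. Let $P,Q$ be coprime homogeneous polynomials on $\PP^n$ of the same degree $k$, with $P$ vanishing on $p(\Sigma)$. Using Fubini--Study norms, put
$$\sigma=-\log\sum\|Q_i\|^2,\qquad \tau=-\log(\|P\|^2+\|Q\|^2)\circ p .$$
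We scale the polynomials so that $\sigma,\tau\ge2$. Both $-\sigma$ and $-\tau$ are $C\chi$-plurisubharmonic (psh).

Let $\overline W$ be the normalization of the conductor divisor in the normalization of $X_0$. It is generically a double cover of $\bigcup D_\alpha$, with involution $\iota$. Put $W=\{Q\circ p\neq0\}\subset\overline W$. Let $m$ be the locally constant function on $W$ that equals $m_\alpha$ over $D_\alpha$.

\begin{lemma}\label{lem-tube}
One can choose $P,Q$ so that $W$ is smooth, $\iota$ acts freely on it, $W/\iota=\Sigma\cap\{Q\circ p\ne0\}$, and the following holds. There are $\iota$-invariant \'etale coordinates $w_2,\dots,w_n$ on $W$, an invariant algebraic unit $b$ on $W$, and a constant $C_0$, such that the quotient of the tube
$$\big\{(x,y,t,w)\in\C^3\times W:\ xy=b(w)t^m,\ \ |x|,|y|,|t|<e^{-C_0\tau(w)}\big\}$$
by $(x,y,t,w)\mapsto(y,x,t,\iota w)$ is isomorphic over $B$ to an open subset of $\X$. This subset contains the ball of radius $e^{-C\tau(w)}$ about each $w$. The isomorphism, its local inverses, and the coefficients of the $e_i$ in the frame $(\frac{dx}{x}\wedge dw_2\wedge\dots\wedge dw_n)^{\otimes r}$ are bounded by $e^{C\tau(w)}$, together with their derivatives up to any fixed order.
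\end{lemma}

\begin{proof}
A general linear projection maps a Zariski neighborhood of the generic points of the $D_\alpha$ isomorphically onto an open part of a hypersurface
$$\{F(z,w,t)=0\}\subset\C^2\times\C^{n-1}\times B,$$
with $F$ polynomial in $(z,w)$. Generically on $D_\alpha$, the map $w$ is \'etale and $H_0=\frac12F_{zz}$ is nondegenerate. The isotropic lines of $H_0$ correspond to the two branches of $X_0$. Hence, as a quadratic form, $H_0=a_0\,l\cdot\iota^*l$, where $l$ is a linear form with coefficients rational on $\overline W$ and $a_0$ is an invariant rational function.

Let $z_c(w,t)$ be the nearby critical point of $F(\cdot,w,t)$. The Taylor coefficients in $t$ of the critical value are rational on $D_\alpha$. They do not all vanish, because $X_t$ is smooth. So the critical value is $a_1(w)t^mJ(w,t)$, with $a_1\not\equiv0$ and $J(w,0)=1$.

Taylor's formula with integral remainder gives $F=F(z_c)+H(z-z_c,z-z_c)$, with $H$ close to $H_0$. Put
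$$z'=(H_0^{-1}H)^{1/2}(z-z_c),\qquad x=J^{-1/2}\,l(z'),\qquad y=J^{-1/2}\,\iota^*l(z'),$$
with the square roots close to the identity. The equation $F=0$ becomes $xy=bt^m$ with $b=-a_1/a_0$, and $\iota$ exchanges $x$ and $y$.

This construction fails only on an algebraic subset of $\Sigma$ of dimension at most $n-2$. We enlarge that set so that it contains the smaller components of $\Sigma$, and so that $w$ is finite and \'etale from its complement onto an open subset of $\C^{n-1}$. Choose $Q$ to vanish on the image of the set under $p$.

By the {\L}ojasiewicz inequality, all the rational data above are bounded by $e^{C\tau}$, and so are $H_0^{-1}$, $a_0^{-1}$ and $a_1^{-1}$. For the same reason, two points of $W/\iota$ with equal coordinates $w_j$ are at distance at least $e^{-C\tau}$. The implicit function theorem and the power series for the square roots therefore apply on polydiscs of radius $e^{-C\tau}$. Cauchy's estimates give the remaining bounds.
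\end{proof}

We work on the tube itself, so integrals over it carry a factor $\frac12$. Put
$$\xi=-\log|x|^2,\qquad\eta=-\log|y|^2,\qquad\varrho=\min(\xi,\eta).$$
On $X_t$ we have $\xi+\eta=\lambda(w)$, where $\lambda=ms-\log|b|^2=ms+O(\tau)$ is pluriharmonic in $w$. Let $dV=\prod_j\I\,dw_j\wedge d\bar w_j$ and
$$d\nu=\frac{\I\,dx\wedge d\bar x}{|x|^2}\wedge dV=d\xi\,d(\arg x)\,dV .$$
Define $\psi$ and $\phi$ by $\Omega_t=e^\psi d\nu$ and $\omega_t^n=e^\phi d\nu$. Let $\psi_W$ be the restriction of $\psi$ to $W$. After increasing $C_0$, Lemma \ref{lem-tube} gives $|\psi_W|\le C\tau$ and
\begin{equation}\label{e-tube}
\begin{gathered}
|\psi-\psi_W(w)|+|\tau-\tau(w)|\le e^{C\tau(w)}(|x|+|y|+|t|),\\
\min(\sigma,s)=\min(\varrho,s)+O(\tau(w)).
\end{gathered}
\end{equation}
The second line holds because $e^{-\sigma}+|t|^2$ and $|x|^2+|y|^2+|t|^2$ both agree with $d^2$ up to a factor $e^{C\tau}$.

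\subsection{General estimates on smooth fibers}
Write $\omega_t=\chi+\ddc\varphi_t$, with $\omega_t^n=e^{\varphi_t}\Omega_t$. The $\varphi_t$ form a smooth function $\varphi$ on $\X\setminus X_0$. Schumacher \cite{Sch} proved that on this total space
\begin{equation}\label{e-sch}
\chi_\varphi\ge0,\qquad\pi_*(\chi_\varphi^{n+1})=(n+1)\,g\,\I\,dt\wedge d\bar t .
\end{equation}
Part (1) of the next proposition is due to Song--Sturm--Wang \cite{SSW2}. We recall their barrier, since we need it again later.

\begin{proposition}\label{prop-gen}
\leavevmode
\begin{enumerate}
\item $-C\log\min(\sigma,s)\le\varphi_t\le C$.
\item $\chi\le s^C\omega_t$ and $|d\varphi_t|_\chi\le s^Cd^{-C}$ on $X_t$.
\item $|\partial g/\partial t|\le|t|^{-C}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Ambient holomorphic $n$-forms restrict to sections of $K_{\X/B}$, and they generate it outside $\Sigma$. Hence
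$$c\,\chi^n\le\Omega_t\le d^{-C}\chi^n .$$
The upper bound for $\varphi_t$ follows by evaluating the equation at a maximum point.

Take a log resolution $\mathcal Y$ of $(\X,X_0)$ by blow-ups over $\Sigma$, on which the strict transform of $X_0$ is smooth. Let $S_j$ be defining sections of the exceptional divisors, and put $\sigma_j=-\log\|S_j\|^2\ge1$. For suitable metrics and constants $c_j>0$, the form $\chi-\sum c_j\ddc\sigma_j$ agrees on the fibers $X_t$ with a K\"ahler form $\omega_{\mathcal Y}$. On these fibers,
$$\omega_{\log}=\omega_{\mathcal Y}+\sum\I\partial\sigma_j\wedge\bar\partial\sigma_j$$
is uniformly equivalent to a metric on the relative logarithmic tangent bundle. Log canonicity therefore gives $\Omega_t\le C\omega_{\log}^n$.

Put $\rho=3n+\sum(c_j\sigma_j+c\log\sigma_j)$, with $c$ small. Then $\chi-\ddc\rho\ge c'\rho^{-2}\omega_{\log}$. The function $v=-3n\log\rho$ satisfies
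$$\chi_v\ge\frac{3n}{\rho}(\chi-\ddc\rho),\qquad\text{so that}\qquad\chi_v^n\ge c''e^v\Omega_t .$$
The maximum principle gives $\varphi_t\ge v-C$. Since $t$ and the $Q_i$ vanish on all exceptional divisors, $\rho\le C\min(\sigma,s)$.

(2) The Chern--Lu inequality for $X_t\to\PP^N$ gives
$$\Delta_{\omega_t}\big(\log\mathrm{tr}_{\omega_t}\chi-C\varphi_t\big)\ge\mathrm{tr}_{\omega_t}\chi-C' .$$
By (1) and the maximum principle, $\chi\le s^C\omega_t$. Comparing determinants, we get $\omega_t\le s^Cd^{-C}\chi$. The interior gradient estimate for the Euclidean Poisson equation in a box then bounds $d\varphi_t$.

(3) On $X_t$ we have $d\ge c|t|$. So in each box, $\omega_t$ is within a factor $|t|^{-C}$ of the Euclidean metric. Calabi's interior third order estimate depends polynomially on this factor and on the inverse radius (see \cite{SW}). Together with Schauder estimates on rescaled balls, it bounds each fiberwise derivative of $\varphi$ by a power of $|t|^{-1}$.

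Lift the coordinate vector fields of $B$ by a partition of unity subordinate to boxes. The lifts have polynomially bounded derivatives. Differentiating the Monge--Amp\`ere equation along them, we find that each derivative $\dot\varphi$ in the base directions satisfies $(\Delta_{\omega_t}-1)\dot\varphi=f$, where $f$ involves fewer base derivatives of $\varphi$. By induction, the maximum principle and Schauder estimates bound every derivative of $\varphi$ by a power of $|t|^{-1}$. Now use \eqref{e-sch}.
\end{proof}

For a bounded $\chi$-psh function $u$ on $X_t$, put
$$E_t(u)=\frac1{n+1}\sum_{j=0}^n\int_{X_t}u\,\chi_u^j\wedge\chi^{n-j},\qquad\F_t(u)=E_t(u)-\int_{X_t}e^u\Omega_t .$$
The energy $E_t$ is concave:
\begin{equation}\label{e-conc}
E_t(u')-E_t(u)\le\int_{X_t}(u'-u)\chi_u^n .
\end{equation}
It follows that $\varphi_t$ maximizes $\F_t$. Define
$$G(t)=E_t(\varphi_t)-E_t(q).$$
For $u$ smooth on the total space we have the standard identity $(n+1)\ddc E_t(u)=\pi_*(\chi_u^{n+1}-\chi^{n+1})$. Hence
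\begin{equation}\label{e-pot}
g=\partial_t\partial_{\bar t}G,\qquad G\le C .
\end{equation}
The term $E_t(q)$ is the fiber integral of a smooth ambient form. By Barlet's theorem \cite{Ba}, such an integral is a constant plus $O(|t|^c)$. Thus
\begin{equation}\label{e-max}
G(t)=\max\F_t+\mathrm{const}+O(|t|^c).
\end{equation}

\subsection{The collapsing part}
By adjunction \cite{K1}, $K_{\X/B}$ pulls back to $K_{\overline W}+\mathrm{Diff}$, and the pair $(\overline W,\mathrm{Diff})$ is log canonical. Berman--Guenancia \cite{BG} proved that a log canonical pair with ample log canonical divisor has a K\"ahler--Einstein metric of full volume. In our notation, there is a $\chi$-psh function $\varphi_W$ on $\overline W$, smooth on $W$, such that $\phi_W=\psi_W+\varphi_W$ and $\omega_W=\ddc\phi_W$ satisfy
\begin{equation}\label{e-W}
\omega_W^{n-1}=e^{\phi_W}dV,\qquad\frac12\int_W\frac1m\,\omega_W^{n-1}=(2\pi)^{n-1}\delta .
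\end{equation}
Moreover $-C\log\tau\le\varphi_W\le C$. For the lower bound, form the barrier $v$ above on a log resolution of $\overline W$, using all components of the complement of $W$. Then apply the comparison principle for potentials of full mass \cite{BEGZ}.

Fix the scales
$$A=C_*\log s,\qquad L=s^{3/5},\qquad\ell=s^{9/10}.$$
We take $C_*$ so large that $|\varphi_{t'}|\le A-3\log s$ whenever $|t|^2\le|t'|\le|t|$. For such $t'$,
\begin{equation}\label{e-A}
e^{-A}\int_{X_{t'}}\Omega_{t'}\le Vs^{-3}.
\end{equation}
The \emph{neck} $\N_{t'}$ is the part $\{\tau(w)<4L,\ \varrho>\ell\}$ of the tube over $t'$. A bar over a function denotes its mean over the circles $|x|=\mathrm{const}$.

The next lemma says that on a long cylinder only the rotation-invariant mode of a subharmonic function matters. We shall use it both on the necks and on the base.

\begin{lemma}\label{lem-cyl}
Let $f$ be smooth and subharmonic on the annulus $|\xi-\xi_0|<R$, where $R\ge20$. Suppose that $|f|\le M$, that $|x\partial_xf|\le K$ with $K\ge2$, and that $\bar f'(\xi+1)-\bar f'(\xi)\le\epsilon$ wherever this is defined. Then on the circle $\xi=\xi_0$,
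$$|f-\bar f|\le C\big(\epsilon\log K+K^{-1}+Me^{-R/4}\big).$$
\end{lemma}

\begin{proof}
Use the flat coordinate $\log x=\rho+\I\vartheta$, and consider the kernel
$$\Gamma=\frac1{2\pi}\log\big|1-e^{-|\rho|+\I\vartheta}\big| .$$
Its Laplacian is the Dirac mass at the origin minus the uniform probability measure on $\{\rho=0\}$. The kernel and its gradient decay like $e^{-|\rho|}$. So, with a cutoff $\zeta$ that vanishes near the two ends of the annulus, Green's formula gives
$$f-\bar f=\Gamma*(\zeta\Delta f)+O(Me^{-R/4})$$
near $\xi=\xi_0$. Average this identity over a flat disk of radius $K^{-2}$. The left side changes by $O(K^{-1})$, and the averaged kernel is bounded by $Ce^{-|\rho|}\log K$. The measure $\Delta f$ has mass at most $C\epsilon$ on each band of unit width, so the estimate follows.
\end{proof}

The hyperbolic metric on the annulus $0<\xi<a$ has weight
$$f_a(\xi)=\log\frac{2\pi^2}{a^2\sin^2(\pi\xi/a)},\qquad f_a''=e^{f_a}.$$
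For normal crossing degenerations, subsequential limits on the necks were found by Zhang \cite{Zh}. We need the exact profile, and we need it for all stable degenerations.

\begin{proposition}\label{prop-neck}
\leavevmode
\begin{enumerate}
\item On $\N_t$ we have $|\phi-\bar\phi|\le CAL/\ell$.
\item Uniformly for $\tau(w)<4L$ and for $\xi/(ms)$ in a compact subset of $(0,1)$,
$$\phi\le\phi_W+\log n+f_{ms}(\xi)+o(1).$$
\item If $w$ also stays in a compact subset of $W$, then equality holds in \textup{(2)}.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider a point with $\tau(w)<4L$ and $\varrho>\ell/4$. Since $\chi\le s^C\omega_t$, its $\omega_t$-ball of radius $e^{-CL}$ lies in the tube, over a small coordinate ball of $W$. There $\xi$ and the real and imaginary parts of the $w_j$ are harmonic, with oscillation $O(s)$. The Cheng--Yau estimate \cite{CY} bounds their gradients by $e^{CL}$.

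So $\omega_t$ dominates $e^{-CL}$ times the flat metric in the coordinates $(\log x,w)$. Its determinant $e^\phi$ is at most $e^{CL}$, so $\omega_t$ is also at most $e^{CL}$ times the flat metric.

On each cylinder $w=\mathrm{const}$, the subharmonic function $\phi-\psi_W$ is thus $O(A)$ and has Laplacian at most $e^{CL}$. Where $\varrho>\ell/2$, its gradient is at most $e^{CL}$ and its convex mean has slope $O(A/\ell)$. Apply Lemma \ref{lem-cyl}.

(2) On $W$, put $\gamma=\varphi_W-q+\tau/(kr)+C$. Then $\ddc\gamma=\omega_W$, and $n+c\tau\le\gamma\le C'\tau$ if $C$ is large. For a solution $f$ of $f''=e^f$ and a small $\epsilon>0$, the functions
$$\Phi_\pm=\phi_W+\log n+f(\xi)\pm\epsilon\gamma$$
are strictly psh and satisfy
$$(\ddc\Phi_\pm)^n=(1\pm\epsilon)^{n-1}e^{\mp\epsilon\gamma}\,e^{\Phi_\pm}d\nu .$$
So $\Phi_+$ is a supersolution and $\Phi_-$ is a subsolution of the equation $(\ddc\phi)^n=e^\phi d\nu$.

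Take $\epsilon=s^{-3/4}$ and $f=f_{ms-2\ell}(\xi-\ell)$ on the domain
$$\{\tau(w)<s^{4/5},\ \ \ell<\xi<ms-\ell\},$$
which is relatively compact in the tube. At the two ends $\Phi_+$ tends to $+\infty$. Where $\tau(w)=s^{4/5}$ we have $\Phi_+-\psi_W\ge cs^{1/20}-C\log s$, whereas $\phi-\psi_W\le C$. Hence $\phi\le\Phi_+$. Since $\epsilon L\to0$, this proves (2).

(3) Take $\epsilon=1/\log s$ and $f=f_{ms+2\sqrt s}(\xi+\sqrt s)$ on the domain
$$\{\tau(w)<(\log s)^3,\ \ (\log s)^4<\xi<ms-(\log s)^4\}.$$
Where $\tau(w)=(\log s)^3$, we have $\Phi_--\psi_W\le-c(\log s)^2\le\phi-\psi_W$. At the two ends $\Phi_--\psi_W\le C-\log s$, whereas $\phi-\psi_W\ge-C\log\log s$ by \eqref{e-tube} and Proposition \ref{prop-gen}(1). Hence $\phi\ge\Phi_-$, which proves (3).
\end{proof}

\section{Construction of almost maximizing potentials}\label{sec-3}

Put $c_0=2\pi^2n(2\pi)^n\delta$. This section proves the following comparison between two fibers.

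\begin{theorem}\label{thm-comp}
Let $s'=-\log|t'|^2$. Uniformly for $s<s'\le2s$,
$$G(t')\ge G(t)-c_0\frac{s'-s}{s^2}-o(s^{-1}).$$
If $X_0$ is normal, then $G(t')\ge G(t)-Cs^{-2}(\log s)^4$.
\end{theorem}

By \eqref{e-max}, it is enough to turn $\varphi_t$ into a $\chi$-psh function on $X_{t'}$ while keeping track of $\F$.

\subsection{Cutting off in codimension two}
Put
$$\hat\tau=\min(\tau,2L),\qquad\hat\sigma=\min(\sigma,8\ell),\qquad a=2A/L,\qquad a'=s^{-49/50}.$$
On $X_t$ define
$$u_0=(1-\kappa)\varphi_t-a\hat\tau-a'\hat\sigma,$$
where $\kappa=Ca$ is chosen so that $u_0$ is $\chi$-psh. Then $|u_0|\le CA$, and
\begin{equation}\label{e-low}
u_0\le-\tfrac32A\qquad\text{where }\tau\ge\tfrac9{10}L .
\end{equation}
The term $a'\hat\sigma$ will keep the waist of each neck away from its ends.

\begin{lemma}\label{lem-loss}
$\F_t(\varphi_t)-\F_t(u_0)\le C(A^4L^{-2}+a'^2A\ell)=o(s^{-1})$.
\end{lemma}

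\begin{proof}
Let $v=u_0-\varphi_t$, so that $v\le\kappa A\le1$. By \eqref{e-conc} and integration by parts, the left side is at most
\begin{equation}\label{e-second}
\int(e^v-1-v)\,\omega_t^n+\sum_{j=0}^{n-1}\int\I\partial v\wedge\bar\partial v\wedge\omega_t^j\wedge\chi_{u_0}^{n-1-j}.
\end{equation}
The first integrand is at most $v^2$. So we may estimate the three terms of $v$ separately.

Let $T$ be a product of $n-1$ positive currents $\chi_u$ with $|u|\le CA$. We claim that
$$\int\hat\sigma\,\omega_t^n,\qquad\int\hat\tau\,\chi\wedge T,\qquad\int\I\partial\hat\tau\wedge\bar\partial\hat\tau\wedge T=-\int\hat\tau\,\ddc\hat\tau\wedge T$$
are all $O(A)$. Both $\ddc\hat\sigma$ and $\ddc\hat\tau$ are differences of closed positive currents in bounded cohomology classes. Hence, by integration by parts, replacing one factor $\chi_u$ by $\chi_q$ changes each integral by $O(A)$.

After all factors are replaced, we can push forward to $\PP^n$. The first integral is then bounded because $\sigma\le C-\log\|P\|^2\circ p$. The other two are bounded because $\log(\|P\|^2+\|Q\|^2)$ belongs to $W^{1,2}(\PP^n)$, its polar set having codimension two \cite[III.4]{De}. This proves the claim.

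The measure $\ddc(\hat\tau^2)\wedge T$ has integral zero and is bounded above by
$$\big(2\I\partial\hat\tau\wedge\bar\partial\hat\tau+C\hat\tau\chi\big)\wedge T .$$
Its total variation is therefore $O(A)$, and the same replacement gives $\int\hat\tau^2\omega_t^n\le CA^2$. We also have
$$\int\hat\sigma^2\omega_t^n\le CA\ell,\qquad\int\I\partial\hat\sigma\wedge\bar\partial\hat\sigma\wedge T\le C\ell,\qquad\int\I\partial\varphi_t\wedge\bar\partial\varphi_t\wedge T\le CA .$$
So \eqref{e-second} is at most $C(a^2A^2+a'^2A\ell)$. Finally, $L^{-2}=s^{-6/5}$ and $a'^2\ell=s^{-53/50}$.
\end{proof}

To localize $\F_t$, we use the measure
$$\mathfrak m(u)=\frac{u+A}{n+1}\sum_{j=0}^n\chi_u^j\wedge\chi^{n-j}-e^u\Omega_t ,$$
whose total mass is $\F_t(u)+AV$. We use the same notation on $X_{t'}$, with the same $A$.

This measure is stable under uniform perturbations. Let $f_j,f_j'$ be psh on a ball of radius at most $1$ in $\C^n$, bounded by $M$, with $|f_j-f_j'|\le\epsilon$. If $\zeta$ is supported in the concentric ball of half the radius, then
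\begin{equation}\label{e-cln}
\Big|\int\zeta f_0\bigwedge_{j=1}^n\ddc f_j-\int\zeta f_0'\bigwedge_{j=1}^n\ddc f_j'\Big|\le C\epsilon M^n\|\zeta\|_{C^2}.
\end{equation}
To see this, change one function at a time, move $\ddc$ off the difference, and apply the Chern--Levine--Nirenberg inequalities.

\subsection{The inner part}
\emph{Step 1: rotation invariance.} Put $a''=s^{-11/10}$. Since $a''<a'$, the function $\beta_1=\psi+u_0+a''\hat\sigma$ is psh on $\N_t$. Let $\beta_1^*$ be its supremum over the rotations of $x$, which is continuous and psh. By \eqref{e-tube}, $\hat\sigma=\min(\varrho,8\ell)+O(L)$. Together with Proposition \ref{prop-neck}(1), this gives
$$0\le\beta_1^*-\beta_1\le CAL/\ell=o(a''\ell).$$
Define
$$\beta=\max\Big\{\beta_1-a''\hat\sigma,\ \ \beta_1^*-a''\big(2\ell+\tfrac12\min(\varrho,8\ell)\big)\Big\}.$$
This function is psh and invariant under the involution. The first entry is the larger one where $\varrho\le3\ell$, and the second where $\varrho\ge5\ell$. So $\beta=\psi+u_0$ near the ends of the neck, $\beta$ is rotation-invariant where $\varrho\ge5\ell$, and everywhere
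\begin{equation}\label{e-beta}
0\le\beta-\psi-u_0\le Cs^{-1/5}.
\end{equation}

Let $u=\max(\beta-\psi,-A)$ on the neck, and $u=\max(u_0,-A)$ elsewhere. By \eqref{e-low} these definitions fit together to a $\chi$-psh function on $X_t$. Since $u\ge u_0$, we have $E_t(u)\ge E_t(u_0)$. The neck has $\omega_t^n$-volume at most $CA/\ell$, because $\int\hat\sigma\,\omega_t^n\le CA$. So \eqref{e-A} and \eqref{e-beta} give $\int(e^u-e^{u_0})\Omega_t\le CAs^{-11/10}$. By Lemma \ref{lem-loss},
\begin{equation}\label{e-u}
\F_t(u)\ge\max\F_t-o(s^{-1}).
\end{equation}

\emph{Step 2: lengthening the neck.} Fix $w$. Up to a function of $w$ and an error $O(s^{-1/5})$, the function $\beta$ equals
$$(1-\kappa)\bar\phi-a'\min(\varrho,8\ell).$$
The mean $\bar\phi$ is convex in $\xi$, with oscillation $O(A)$ on an interval of length at least $s/2$. Hence
$$\beta(8\ell,w)-\beta(7\ell,w)\le CA\ell/s-a'\ell+Cs^{-1/5}<0 .$$
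By convexity, $\beta$ decreases in $\xi$ for $5\ell\le\xi\le7\ell$. By symmetry, it decreases in $\eta$ for $5\ell\le\eta\le7\ell$.

On $\N_{t'}$ we have $\xi+\eta=\lambda(w)+h$, where $h=m(s'-s)$. Where $\xi\le7\ell$, let $\beta'$ equal $\beta$ as a function of $(x,w)$. Where $\eta\le7\ell$, let it equal $\beta$ as a function of $(y,w)$. Where $\varrho>5\ell$, put
\begin{equation}\label{e-graft}
\beta'(\xi,w)=\inf\big\{\beta(\xi_1,w):\ \xi-h<\xi_1<\xi,\ \ 5\ell<\xi_1<\lambda(w)-5\ell\big\}.
\end{equation}
These definitions agree on the overlaps, by the monotonicity just proved. Formula \eqref{e-graft} cuts the graph of $\beta(\cdot,w)$ at a minimum and inserts a horizontal segment of length $h$. This description shows that $\beta'$ is invariant under the involution. Since $\lambda$ is pluriharmonic, Kiselman's minimum principle \cite{Ki} shows that $\beta'$ is psh.

Put $u_\N=\max(\beta'-\psi,-A)$. By \eqref{e-low}, it equals $-A$ where $\tau\ge L$.

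\emph{Step 3: the change in the functional.} Let $\zeta_\N$ be a product of cutoff functions of $\xi/\ell$, $\eta/\ell$ and $\tau(w)/L$, symmetric in $\xi$ and $\eta$. We take it compactly supported in the neck, and equal to $1$ where $\varrho\ge2\ell$ and $\tau(w)\le3L$.

\begin{proposition}\label{prop-inner}
$$\int_{X_{t'}}\zeta_\N\,\mathfrak m(u_\N)\ge\int_{X_t}\zeta_\N\,\mathfrak m(u)-c_0\frac{s'-s}{s^2}-o(s^{-1}).$$
\end{proposition}

\begin{proof}
On both necks $|\psi-\psi_W|\le e^{-\ell/3}$. In the coordinates $(\log x,w)$, the support of $\zeta_\N$ is covered by $e^{CL}$ balls of radius $e^{-CL}$. By \eqref{e-cln}, we may therefore replace $\psi$ by $\psi_W$ throughout, with an error $e^{CL-\ell/3}$. The two weights become
$$\theta=\max(\beta,\psi_W-A),\qquad\theta'=\max(\beta',\psi_W-A),$$
and $\theta'$ is obtained from $\theta$ by the operation \eqref{e-graft}. We claim that, for each $j$, the measure
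\begin{equation}\label{e-meas}
(\theta-\psi_W+A)\,(\ddc\theta)^j\wedge(\ddc\psi_W)^{n-j}
\end{equation}
and the corresponding measure for $\theta'$ give the same integral to $\zeta_\N$.

The two measures coincide where $\varrho<7\ell$. So it is enough to test them against a function of $w$ with small support, multiplied by a cutoff in $\varrho$ that is supported in $\varrho>5\ell$ and equals $1$ for $\varrho\ge6\ell$. Regularize $\theta$ by convolution in $(\xi,w)$ and add $\epsilon(\xi-\eta)^2$. Both \eqref{e-graft} and \eqref{e-meas} are continuous under locally uniform convergence. We may thus assume that $\theta$ is smooth and strictly convex in $\xi$, with its minimum at a point $\xi_*(w)$ where $\varrho>6\ell$.

Then $\theta'$ is piecewise smooth and $C^1$, hence $C^{1,1}$, so its measures are absolutely continuous. On the inserted region $\xi_*<\xi<\xi_*+h$, both $\theta'$ and $\psi_W$ depend only on the $n-1$ variables $w$, so the measures vanish. The two remaining regions are identified biholomorphically with $\{\xi<\xi_*\}$ and $\{\xi>\xi_*\}$ in $\N_t$, and this identification takes $\theta'$ to $\theta$. The claim follows.

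Only the volume term changes. It increases by at most
$$\frac12\cdot2\pi\int_{\{\tau<4L\}}h\,e^{\theta(ms/2,\,w)}\,dV .$$
By \eqref{e-beta} and Proposition \ref{prop-neck}(2), uniformly in $w$,
$$e^{\theta(ms/2,\,w)}\le(1+o(1))\frac{2\pi^2n}{m^2s^2}\,e^{\phi_W}+e^{\psi_W-A}.$$
The last term contributes $O(s^{-3})$ by \eqref{e-A}, since $h$ is at most a constant times the length of the neck. By \eqref{e-W}, the first term contributes at most $(c_0+o(1))(s'-s)/s^2$.
\end{proof}

\subsection{The outer part}
Consider the points of $\X$ that lie over the disk of radius $|t|$ and satisfy $\tau\le2L$ and $\zeta_\N\ne1$. They satisfy $d\ge e^{-2\ell}$. Indeed, a point with $\tau\le2L$ and $d<e^{-2\ell}$ lies in the tube, with $\varrho>3\ell$ and $\tau(w)<3L$.

Cover this set by at most $e^{C\ell}$ boxes $U_i$ of radius $e^{-C\ell}$. We choose them so that the boxes of half the radius still cover it, and so that the doubled boxes are defined and avoid the part $\varrho\ge3\ell$ of the neck. By Proposition \ref{prop-gen}(2), $u$ has Lipschitz constant at most $e^{C\ell}$ on the doubled boxes.

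Each box gives a biholomorphism $\Xi_i:U_i\cap X_{t'}\to U_i\cap X_t$, which moves points by at most $e^{C\ell}|t|$. Define $u_i$ by
$$e^{u_i}\Omega_{t'}=\Xi_i^*(e^u\Omega_t).$$
It is $\chi$-psh, and $|u_i-u\circ\Xi_i|\le e^{C\ell}|t|$.

The fiber $X_{t'}$ is now covered by the boxes, the neck, and the set $\{\tau>L\}$. These carry the $\chi$-psh functions $u_i$, $u_\N$ and $-A$ respectively. Where a box meets the neck, $\beta'$ is also the pullback of $\beta$ by a map that moves points by at most $e^{C\ell}|t|$. Since $|t|=e^{-s/2}$, the Lipschitz bound and \eqref{e-low} show that any two of our functions differ by at most $e^{-s/4}$ on their common domain.

We glue them by Richberg's method \cite{Ri}. Index all the functions as $u_j$. Choose cutoffs $\zeta_j$, compactly supported in their domains, such that $|\ddc\zeta_j|_\chi\le e^{C\ell}$ and the sets $\{\zeta_j=1\}$ cover $X_{t'}$. Put
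$$u'=(1-e^{-s/5})\max_j\big(u_j+2e^{-s/4}\zeta_j\big).$$
An entry does not attain the maximum near the boundary of its domain. The factor in front absorbs the Hessians of the cutoffs. So $u'$ is a bounded $\chi$-psh function on $X_{t'}$, and $|u'-u_j|\le CAe^{-s/5}$ for every $j$.

\begin{proof}[Proof of Theorem \ref{thm-comp}]
Complete $\zeta_\N$ to a partition of unity over the disk of radius $|t|$. Use functions supported in the boxes, with $C^2$ norms at most $e^{C\ell}$, and one function supported in $\{\tau>L\}$.

On $\{\tau>L\}$, both $\mathfrak m(u)$ and $\mathfrak m(u')$ have total variation $O(s^{-3})$, by \eqref{e-A}. By \eqref{e-cln}, the total contributions of the boxes to $\int\mathfrak m(u)$ and $\int\mathfrak m(u')$ differ by at most $e^{C\ell-s/5}$. On the neck we may replace $u'$ by $u_\N$, with an error of the same size. Proposition \ref{prop-inner} now gives
$$\F_{t'}(u')\ge\F_t(u)-c_0\frac{s'-s}{s^2}-o(s^{-1}).$$
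The first assertion follows from \eqref{e-u} and \eqref{e-max}.

If $X_0$ is normal, then $W$ is empty, $\tau=\infty$ on $\Sigma$, and there is no inner part. In this case take $L=\ell=\epsilon_0s$, $a'=0$ and $u=\max(u_0,-A)$. The constants in the factors $e^{C\ell}$ do not depend on $\epsilon_0$. So for small $\epsilon_0>0$, the argument above gives $\F_{t'}(u')\ge\F_t(u_0)-O(s^{-3})$. The loss in Lemma \ref{lem-loss} is now at most $CA^4s^{-2}$.
\end{proof}

\section{The Weil--Petersson metric}\label{sec-4}

From now on, a bar denotes the mean over the circles $|t|=\mathrm{const}$, regarded as a function of $s$. By \eqref{e-pot}, $\bar G$ is convex and bounded above. Hence $\bar G'\le0$.

\begin{proposition}\label{prop-slope}
$\bar G'(s)=-(c_0+o(1))\,s^{-2}$.
\end{proposition}

\begin{proof}
For fixed $0<\epsilon<1$, convexity and Theorem \ref{thm-comp} give
$$\bar G'((1+\epsilon)s)\ge\frac{\bar G((1+\epsilon)s)-\bar G(s)}{\epsilon s}\ge-\frac{c_0+o(1)}{s^2}.$$
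Letting $\epsilon\to0$, we get $\liminf s^2\bar G'(s)\ge-c_0$.

For the opposite inequality, use $(x,t,w)$ as coordinates on the tube. For large $R$ put
$$\phi_R(z_1,z_2,w)=\phi(e^{-Rz_1},e^{-Rz_2},w)+2\log R .$$
These functions are psh by \eqref{e-sch}. Write $\xi_1=2\,\mathrm{Re}\,z_1$ and $s_1=2\,\mathrm{Re}\,z_2$. By Proposition \ref{prop-neck}(3), $\phi_R$ converges locally uniformly on $\{0<\xi_1<ms_1,\ w\in W\}$ to
$$\phi_W+\log n+f_{ms_1}(\xi_1).$$
With $\vartheta=\pi\xi_1/(ms_1)$, the real Hessian of the last term is
$$2\,d\vartheta^2+2\big(d\log(s_1\sin\vartheta)\big)^2 .$$
Its determinant is $4\pi^2/(m^2s_1^4)$. By Bedford--Taylor continuity,
$$(\ddc\phi_R)^{n+1}\longrightarrow n(n+1)\frac{4\pi^2}{m^2s_1^4}\,d\xi_1\,ds_1\,d(\mathrm{Im}\,z_1)\,d(\mathrm{Im}\,z_2)\,\omega_W^{n-1}.$$

Fix $S>1$. By \eqref{e-sch} and \eqref{e-pot}, the positive measure $\chi_\varphi^{n+1}$ has mass
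$$2\pi(n+1)\big(\bar G'(SR)-\bar G'(R)\big)$$
over $R<s<SR$. We bound this from below by the mass of the tube. The function $\phi_R$ has period $2\pi/R$ in both imaginary directions. So a unit square in these directions contains $(1+o(1))(R/2\pi)^2$ fundamental domains. Therefore
\begin{align*}
\liminf_{R\to\infty}R^2\big(\bar G'(SR)-\bar G'(R)\big)
&\ge2\pi n\cdot\frac12\int_W\Big(\int_1^S\frac{4\pi^2}{ms_1^3}\,ds_1\Big)\omega_W^{n-1}\\
&=c_0(1-S^{-2}).
\end{align*}
Now use $\bar G'(SR)\le0$ and let $S\to\infty$.
\end{proof}

In particular, $\bar G$ has a finite limit $G_\infty$, and
\begin{equation}\label{e-rate}
0\le\bar G-G_\infty\le C\,\Theta(s)
\end{equation}
with $\Theta=s^{-1}$. If $X_0$ is normal, we may take $\Theta=s^{-2}(\log s)^4$, by summing the second assertion of Theorem \ref{thm-comp} over $s,2s,4s,\dots$.

\subsection*{From the potential to the metric}
For $1\le j\le n$, let $g_j(t)$ be the squared $L^2$ norm of the harmonic representative of
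$$[\mu_t]^j\in H^j\big(X_t,\textstyle\bigwedge^jT_{X_t}\big).$$
Thus $g_1=g$. Put $g_0=V$ and $g_{n+1}=0$.

These classes are meromorphic sections of coherent sheaves on $B$. So on a small punctured disk the cohomology groups have constant dimension, and there is an index $J$ such that $g_j$ is smooth and positive for $j\le J$ and vanishes for $j>J$. If $J=0$, then $g=0$, Proposition \ref{prop-slope} forces $\delta=0$, and both theorems hold. We assume $J\ge1$.

We use the curvature inequality of To--Yeung \cite{TY}; see also \cite{Sch} and \cite[Section 8]{BPW}. It states that, with positive constants $c_1,C_1$ depending only on the normalization of the norms,
\begin{equation}\label{e-ty}
\partial_t\partial_{\bar t}\log g_j\ge c_1\frac{g_j}{g_{j-1}}-C_1\frac{g_{j+1}}{g_j},\qquad1\le j\le J .
\end{equation}
We measure everything against the Poincar\'e metric, and put
$$v_j=(|t|^2s^2)^jg_j,\qquad\Delta_P=|t|^2s^2\,\partial_t\partial_{\bar t}.$$
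On functions of $s$ we have $\Delta_P=s^2\partial_s^2$. By \eqref{e-pot}, $v_1=\Delta_PG$.

\begin{lemma}\label{lem-mean}
$v_j\le C\,\Theta(s)$ for $1\le j\le J$.
\end{lemma}

\begin{proof}
Put $r_{J+1}=0$. Choose $r_J,\dots,r_1$ in turn so that
$$c_1r_j\ge C_1r_{j+1}+2j+8,$$
and let $\epsilon_j=(Vr_1\cdots r_j)^{-1}$.

We first show that the $v_j$ are bounded, as in \cite{TY}. Let $M=\max_{1\le j\le J}(\epsilon_jg_j)^{1/j}$. Where the index $j$ attains this maximum, we have $g_j/g_{j-1}\ge r_jM$ and $g_{j+1}/g_j\le r_{j+1}M$. So \eqref{e-ty} gives $\partial_t\partial_{\bar t}\log M\ge M$, in the sense of supporting functions. Ahlfors' Schwarz lemma gives $M\le C|t|^{-2}s^{-2}$, as required.

Next let $U=\max_{1\le j\le J}\epsilon_jv_j$. Inequality \eqref{e-ty} reads
\begin{equation}\label{e-ty2}
\Delta_P\log v_j\ge c_1\frac{v_j}{v_{j-1}}-C_1\frac{v_{j+1}}{v_j}-2j .
\end{equation}
Where an index $j\ge2$ attains the maximum defining $U$, the right side is at least $8$. Where $j=1$ attains it, the right side is at least $-C$. Since $\Delta_Pv_j\ge v_j\Delta_P\log v_j$, we obtain
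\begin{equation}\label{e-U}
\Delta_PU\ge8U-C_2v_1
\end{equation}
in the sense of supporting functions, and hence in the sense of distributions.

Put $Y=\bar U+C_2(\bar G-G_\infty)-C_3\Theta$. For both choices of $\Theta$ we have $s^2\Theta''\le7\Theta$ on a half-line $s\ge s_0$. By \eqref{e-rate} and \eqref{e-U}, a large $C_3$ gives $s^2Y''\ge8Y$ and $Y(s_0)\le0$. The function $\max(Y,0)$ is then convex and bounded on the half-line, and it vanishes at $s_0$. So it vanishes identically, and $\bar U\le C_3\Theta$.

Finally, \eqref{e-U} implies $\Delta_PU\ge-CU$. The mean value inequality on unit disks in the coordinate $\log t$ then gives $U\le C\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Apply Lemma \ref{lem-mean} with $\Theta=s^{-1}$. By \eqref{e-ty2},
$$\Delta_Pv_1\ge-C_1v_2-2v_1\ge-C/s .$$
Since $\Delta_P(1/s)=2/s$, the function $f=v_1+C_4/s$ is subharmonic for large $C_4$. Its mean $\bar f=s^2\bar G''+C_4/s$ is therefore convex.

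By Proposition \ref{prop-slope}, the convex functions $s\mapsto R\bar f(Rs)$ converge as distributions to $(2c_0+C_4)/s$ when $R\to\infty$. The limit is smooth, so convexity upgrades this to convergence in $C^1_{\mathrm{loc}}$. Thus
$$\bar f=\frac{2c_0+C_4+o(1)}{s},\qquad\bar f'=-\frac{2c_0+C_4+o(1)}{s^2}.$$
In particular, $\bar f'(s+1)-\bar f'(s)=o(s^{-2})$.

Apply Lemma \ref{lem-cyl} in the variable $t$, with $R=s/2$. By Proposition \ref{prop-gen}(3), we may take $K=e^{Cs}$. We get
$$|f-\bar f|\le Cs\cdot o(s^{-2})+O(e^{-cs})=o(s^{-1}).$$
Hence $v_1=(2c_0+o(1))/s$, that is,
$$g=\frac{n(2\pi)^{n+2}\delta+o(1)}{|t|^2s^3}.$$
Substituting $s=2\big|\log|t|\big|$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
This is Lemma \ref{lem-mean} for $j=1$, with $\Theta=s^{-2}(\log s)^4$.
\end{proof}

\end{document}
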